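\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{ques}[thm]{Question}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cd}{\operatorname{cd}_{\QQ}}
\newcommand{\eps}{\epsilon}

\title[A Haagerup inequality for CAT(0) groups]{A Haagerup inequality for CAT(0) groups and some other groups of finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that every CAT(0) group satisfies a Haagerup inequality with polynomial constant, in which the $\ell^2$--norm is replaced by the $\ell^q$--norm for $q=2n/(2n-1)$, where $n\ge1$ is a bound for the rational cohomological dimension.
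A localized form of this inequality is proved for all automatic groups of finite rational cohomological dimension.
It follows that these groups contain no Baumslag--Solitar group $BS(k,l)$ with $|k|\ne|l|$, and that every solvable automatic group is virtually abelian.
The main tool is a notion of median for probability measures on such groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group, let $B_r$ be the ball of radius $r$ about the identity for a left invariant word metric $d$, and let $\lambda$ be the left regular representation.
For $1\le q\le2$, one may ask whether there is a polynomial $P$ such that
\begin{equation}\label{eq:Hq}
\|\lambda(f)\|\le P(r)\,\|f\|_q\qquad\text{whenever }\supp f\subseteq B_r.
\end{equation}
For $q=1$ this is the triangle inequality.
For each $q>1$ it is a real restriction: it forces amenable subgroups to have polynomial growth, and so it fails for $SL_3(\ZZ)$.
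For $q=2$ it is property~(RD) of Jolissaint~\cite{J}, first established for free groups by Haagerup~\cite{Haa}.

Our starting point is the paper of Abadie and Dykema~\cite{AD}.
They use Haagerup's inequality, and a version of it for amalgamated free products, to prove norm convergence of ergodic averages.
What their argument takes from the inequality is that an average of many group elements of controlled length has small operator norm.
Any exponent $q>1$ in~\eqref{eq:Hq} gives this, and it is natural to ask how general the phenomenon is.

Property~(RD) is known for hyperbolic groups~\cite{J},~\cite{dlH}, for cocompactly cubulated groups~\cite{CR}, for $\widetilde A_2$ groups~\cite{RRS} (see~\cite{BN} for a recent proof), for cocompact lattices in $SL_3(\mathbb R)$ and $SL_3(\CC)$~\cite{Laf} and for groups acting on certain $2$--complexes~\cite{BP}, among others.
These proofs depend on a description of the triangles in the space on which the group acts.
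No such description is available for a general CAT(0) group, that is, a group acting properly and cocompactly by isometries on a CAT(0) space.
These groups are among the open cases listed in Chatterji's survey~\cite{Ch}, and we know of no earlier result that gives~\eqref{eq:Hq} for them with any $q>1$.

In Theorem~\ref{thm:main}, we prove that {\em every} CAT(0) group satisfies
\begin{equation}\label{eq:mainintro}
\|\lambda(f)\|\le P(r)\,\|f\|_{2n/(2n-1)}\qquad\text{whenever }\supp f\subseteq B_r.
\end{equation}
Here $n\ge1$ is any upper bound for the rational cohomological dimension $\cd\Gamma$, which is finite.
Thus, an average of $N$ distinct elements of $B_r$ has norm at most $P(r)N^{-1/2n}$.
The proof applies equally to groups acting geometrically on Busemann spaces or on injective metric spaces.
For $n=1$ the exponent is Haagerup's.
For $n\ge2$ the inequality is weaker than property~(RD), and we do not settle whether all CAT(0) groups have that property (see Question~\ref{qn}).

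Most of the proof makes no use of curvature.
In a tree, every finitely supported probability measure has a median, and this alone yields an inequality of Haagerup's type.
Theorem~\ref{thm:median} shows that medians exist in dimension $n$ as well, with filled $n$--simplices in the place of geodesics.
Its proof is an algebraic form of the argument by which Gromov~\cite{Gr} obtained his topological overlap theorem, a generalization of the selection theorem of B\'ar\'any~\cite{Ba}; see also~\cite{DKW}.
What is new is the use of that argument to bound convolutions.
The outcome, Proposition~\ref{prop:ineq}, is an $\ell^{2n}$--estimate for the coefficients of $\lambda$ at vectors supported in a ball.
Its constant is polynomial whenever simplices can be filled with polynomial volume.
Convexity of the metric is then used to pass from vectors supported in a ball to arbitrary vectors.

Proposition~\ref{prop:ineq} applies to all automatic groups of finite rational cohomological dimension, and it bears on two old questions about automatic groups (see~\cite{Rees} for a survey).
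The first is whether an automatic group can contain a Baumslag--Solitar group $BS(k,l)$ with $|k|\ne|l|$.
This was excluded by Gersten and Short~\cite{GS} for biautomatic groups and by Gersten~\cite{Ge} in cohomological dimension two.
Theorem~\ref{thm:sub} excludes it in every finite dimension.
The second is whether a solvable automatic group must be virtually abelian.
This was shown for polycyclic groups by Harkins~\cite{Hark} and for biautomatic groups by Roman'kov~\cite{Ro}.
Corollary~\ref{cor:solv} shows it in general.

The paper is arranged as follows:
section~\ref{sec:free} explains the method for free groups;
section~\ref{sec:median} defines fillings and proves that they give rise to medians;
section~\ref{sec:constr} constructs fillings from combings;
section~\ref{sec:normest} estimates the coefficients of the regular representation;
section~\ref{sec:cat} proves~\eqref{eq:mainintro};
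section~\ref{sec:auto} treats subgroups of automatic groups.

\section{Medians in a free group give a Haagerup inequality}
\label{sec:free}

Let $\Gamma$ be a free group of finite rank, regarded as the vertex set of its Cayley tree.
A finitely supported probability measure $\nu$ on $\Gamma$ has a median, namely a vertex $z$ such that each component of the complement of $z$ has measure at most $1/2$.
Consequently,
\begin{equation}\label{eq:treemedian}
\nu\{x\mid z\in[o,x]\}\ge\tfrac12\qquad\text{for every }o\in\Gamma.
\end{equation}

Let $A,A'\subseteq B_r$.
Let $a(z)$ be the number of $x\in A$ with $z\in[e,x]$, and define $a'$ in the same way from $A'$.
Then $\sum_za(z)\le(r+1)|A|$ and $\sum_za'(z)\le(r+1)|A'|$.
If $A\cap gA'$ is nonempty, let $z$ be a median of the uniform measure on it.
Taking $o=e$ and then $o=g$ in~\eqref{eq:treemedian}, we find that $|A\cap gA'|$ is at most $2a(z)$ and at most $2a'(g^{-1}z)$.
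Hence
\begin{equation}
\sum_g|A\cap gA'|^2\le4\sum_{g,z}a(z)a'(g^{-1}z)\le4(r+1)^2|A|\,|A'|.
\end{equation}
This is a Haagerup inequality for characteristic functions.
Apart from~\eqref{eq:treemedian}, we used only that the sets $[o,x]$ are small and depend equivariantly on $o$ and $x$.

\section{Medians relative to a filling}
\label{sec:median}

In this section we extend~\eqref{eq:treemedian} to higher dimensions.

Let $\Gamma$ be a finitely generated group.
By a {\em $j$--simplex} we mean an element of $\Gamma^{j+1}$.
Let $C_j$ be the rational vector space with the $j$--simplices as basis, and let
\begin{equation}
\partial(x_0,\ldots,x_j)=\sum_{i=0}^j(-1)^i(x_0,\ldots,\widehat{x_i},\ldots,x_j),\quad(j\ge1).
\end{equation}
With the diagonal left action of $\Gamma$, the complex $C_*$ is the standard free resolution of the $\QQ\Gamma$--module $\QQ$.
The {\em support} of a chain is the set of simplices occurring in it with nonzero coefficient.

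\begin{defi}\label{def:filling}
Let $n\ge1$.
A {\em filling of dimension $n$} for $\Gamma$ is an equivariant chain map $\phi:C_*\to C_*$ such that
\begin{itemize}
\item[(i)] $\phi_0$ is the identity and $\phi_j=0$ for $j>n$;
\item[(ii)] for some $D$, every simplex in the support of a chain $\phi_j(x)$ has diameter at most $D$.
\end{itemize}
Its {\em volume} is the function
\begin{equation}
V(r)=\sum_{j=0}^n\max\{|\supp\phi_j(x)|\mid x\in B_r^{j+1}\}.
\end{equation}
The filling is {\em polynomial} if $V$ is bounded by a polynomial.
\end{defi}

\begin{notation}
Fix a filling of dimension $n$.
For $o\in\Gamma$ and $x=(x_1,\ldots,x_n)\in\Gamma^n$, let $H(o;x)\subseteq\Gamma$ be the set of first vertices of the simplices in the supports of the chains
\begin{equation}
\phi_n(o,x_1,\ldots,x_n)\qquad\text{and}\qquad\phi_j(x_1,\ldots,x_{j+1}),\quad(0\le j<n).
\end{equation}
Then
\begin{gather}
H(go;gx)=gH(o;x),\quad(g\in\Gamma), \label{eq:Hequiv} \\
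|H(e;x)|\le V(r),\quad(x\in B_r^n). \label{eq:Hsize}
\end{gather}
\end{notation}

\begin{obs}\label{obs:cone}
Let $\nu$ be a probability measure with finite support $A$.
A $j$--cochain on $A$ is a function $F:A^{j+1}\to\QQ$.
We write $\delta F=F\circ\partial$ and
\begin{equation}
|F|_\nu=\nu^{\otimes(j+1)}\{x\mid F(x)\ne0\}.
\end{equation}
Suppose $\delta F=0$.
If $j=0$, then $F$ is constant, so $|F|_\nu$ is $0$ or $1$.
If $j\ge1$, then for each $v\in A$ the cochain $G_v=F(v,\cdot)$ satisfies $\delta G_v=F$, as one sees by evaluating $\delta F$ at $(v,x_0,\ldots,x_j)$.
Since $\sum_v\nu(v)|G_v|_\nu=|F|_\nu$, there is a $(j-1)$--cochain $G$ with $\delta G=F$ and $|G|_\nu\le|F|_\nu$.
\end{obs}

\begin{thm}\label{thm:median}
Given a filling of dimension $n$ for $\Gamma$, there is $\kappa\in(0,1]$ with the following property.
For every finitely supported probability measure $\nu$ on $\Gamma$ there is $z\in\Gamma$ such that
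\begin{equation}\label{eq:median}
\nu^{\otimes n}\{x\in\Gamma^n\mid z\in H(o;x)\}\ge\kappa\qquad\text{for every }o\in\Gamma.
\end{equation}
\end{thm}

\begin{defi}
An element $z$ satisfying~\eqref{eq:median} is called a {\em median} of $\nu$.
\end{defi}

\begin{proof}[Proof of Theorem~\ref{thm:median}]
Call a simplex of diameter at most $D$ a {\em cell}.
Faces of cells are cells.
Write $[\rho:\tau]$ for the coefficient of $\tau$ in $\partial\rho$.
If $\tau$ is a $j$--cell with $j<n$, then there are at most $M=(n+1)|B_D|$ cells $\rho$ with $[\rho:\tau]\ne0$.

Let $A$ be the support of $\nu$.
For a $j$--cell $\tau$ and $x\in A^{j+1}$, let $F_\tau(x)$ be the coefficient of $\tau$ in $\phi_j(x)$.
Only finitely many of the cochains $F_\tau$ are nonzero.
Since $\phi$ is a chain map,
\begin{equation}\label{eq:dF}
\delta F_\tau=\sum_\rho[\rho:\tau]F_\rho,
\end{equation}
where $\rho$ runs over the $(j+1)$--cells.
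Put $\eps=\max_\tau|F_\tau|_\nu$.
Following Gromov's scheme, we show that
\begin{equation}\label{eq:heavy}
\eps\ge(M+1)^{-n}.
\end{equation}

We define a $j$--cocycle $Z_\tau$ for each $j$--cell $\tau$ by descending induction on $j$.
When $j\ge1$, we also choose $G_\tau$ by Observation~\ref{obs:cone}, so that
\begin{equation}\label{eq:G}
\delta G_\tau=Z_\tau,\qquad|G_\tau|_\nu\le|Z_\tau|_\nu.
\end{equation}
For $j>n$ let $Z_\tau=0$ and $G_\tau=0$.
For $j\le n$ let
\begin{equation}\label{eq:Z}
Z_\tau=F_\tau-\sum_\rho[\rho:\tau]G_\rho.
\end{equation}
Note that~\eqref{eq:Z} holds trivially for $j>n$ too.
The cochain $Z_\tau$ is indeed a cocycle, because~\eqref{eq:dF}, \eqref{eq:G}, \eqref{eq:Z} and $\partial^2=0$ give
\begin{equation}
\delta Z_\tau=\sum_\rho[\rho:\tau](F_\rho-Z_\rho)=\sum_\pi\sum_\rho[\pi:\rho][\rho:\tau]G_\pi=0,
\end{equation}
with $\pi$ running over the $(j+2)$--cells.
By induction, only finitely many $Z_\tau$ and $G_\tau$ are nonzero, and
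\begin{equation}
|Z_\tau|_\nu\le(M+1)^{n-j}\eps,\quad(0\le j\le n).
\end{equation}
If~\eqref{eq:heavy} fails, then $|Z_\tau|_\nu<1$ for each $0$--cell $\tau$, so $Z_\tau=0$ by Observation~\ref{obs:cone}.
Now sum~\eqref{eq:Z} over all $0$--cells.
Since $\phi_0$ is the identity, $\sum_\tau F_\tau$ is the constant function $1$, while $\sum_\tau[\rho:\tau]=0$ for each $1$--cell $\rho$.
We get $0=1$.
This proves~\eqref{eq:heavy}.

Choose a $j$--cell $\tau$ with $|F_\tau|_\nu=\eps$, and let $z$ be its first vertex.
If $j<n$, then the measure in~\eqref{eq:median} is at least $\eps$, by the definition of $H$.
Suppose $j=n$, and let $o\in\Gamma$.
Since $\phi_n\partial=\partial\phi_{n+1}=0$, we have
\begin{equation}
\phi_n(x_0,\ldots,x_n)=\sum_{i=0}^n(-1)^i\phi_n(o,x_0,\ldots,\widehat{x_i},\ldots,x_n).
\end{equation}
Whenever $\tau$ occurs on the left, it occurs in one of the $n+1$ terms on the right.
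Therefore
\begin{equation}
\eps\le(n+1)\,\nu^{\otimes n}\{x\mid\tau\in\supp\phi_n(o,x)\}.
\end{equation}
In both cases~\eqref{eq:median} holds with $\kappa=(n+1)^{-1}(M+1)^{-n}$.
\end{proof}

\section{The construction of fillings in combable groups}
\label{sec:constr}

That a combing yields fillings of simplices is well known; see~\cite{Al}, \cite[Chapter~10]{Ep} and~\cite{Me}.
We give the details, because we need to control the number of simplices and then to cut the chain map off in dimension $n$.

\begin{defi}
We call $\Gamma$ {\em polynomially combable} if there are a constant $K$ and a polynomial $Q$ with the following property.
For every integer $R\ge1$ there are $T\le Q(R)$ and maps $s_0,\ldots,s_T:B_R\to\Gamma$ such that $s_0$ is constantly $e$, $s_T$ is the inclusion, and
\begin{equation}\label{eq:comb}
d(s_t(g),s_{t'}(h))\le Kd(g,h)+K,\quad(g,h\in B_R,\ |t-t'|\le1).
\end{equation}
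\end{defi}

Automatic groups are polynomially combable.
Indeed, each $g$ is represented by an accepted word of length $O(1+d(e,g))$, and one lets $s_t(g)$ be the element represented by its first $t$ letters.
Then~\eqref{eq:comb} follows from the fellow traveller property; see~\cite[Section~2.3]{Ep}.

\begin{prop}\label{prop:filling}
If $\Gamma$ is polynomially combable and $\cd\Gamma\le n$, where $n\ge1$, then $\Gamma$ has a polynomial filling of dimension $n$.
\end{prop}

\begin{proof}
We first construct an equivariant chain map $\psi:C_*\to C_*$, with $\psi_0$ the identity, together with constants $D_j$ and polynomials $P_j$.
They will be such that for $x\in B_r^{j+1}$ the support of $\psi_j(x)$ consists of at most $P_j(r)$ simplices, each having diameter at most $D_j$ and vertices in $B_{P_j(r)}$.

Let $j\ge1$ and suppose this has been done in degrees below $j$.
It suffices to define $\psi_j(x)$ for $x=(e,x_1,\ldots,x_j)$ and to extend equivariantly, since a simplex with vertices in $B_r$ is the translate, by an element of $B_r$, of such an $x$ with vertices in $B_{2r}$.
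Let $c=\psi_{j-1}(\partial x)$.
If $j\ge2$, then $\partial c=0$; if $j=1$, then the coefficients of $c$ sum to zero.
Let $R\ge1$ be the least integer such that all vertices occurring in $c$ lie in $B_R$, and take the corresponding maps $s_0,\ldots,s_T$.
The prism operator
\begin{equation}
h_t(y_0,\ldots,y_k)=\sum_{i=0}^k(-1)^i\big(s_t(y_0),\ldots,s_t(y_i),s_{t+1}(y_i),\ldots,s_{t+1}(y_k)\big)
\end{equation}
is a chain homotopy from $(s_t)_*$ to $(s_{t+1})_*$.
Thus
\begin{equation}
\partial\sum_{t=0}^{T-1}h_t(c)=c-(s_0)_*c=c-a\,\mathbf e_{j-1},
\end{equation}
where $\mathbf e_k$ is the $k$--simplex $(e,\ldots,e)$ and $a$ is the sum of the coefficients of $c$.
For even $k\ge2$ we have $\partial\mathbf e_k=\mathbf e_{k-1}$.
It follows that $a=0$ when $j$ is odd, and that $\partial(a\mathbf e_j)=a\mathbf e_{j-1}$ for every $j$.
So
\begin{equation}
\psi_j(x)=a\,\mathbf e_j+\sum_{t=0}^{T-1}h_t(c)
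\end{equation}
has boundary $c$.
Its support consists of at most $1+jT|\supp c|$ simplices.
By~\eqref{eq:comb}, these have diameter at most $KD_{j-1}+K$ and vertices in $B_{KT}$.
As $R$, $T$ and $|\supp c|$ are polynomially bounded in terms of $\max_id(e,x_i)$, the induction is complete.

Since $\cd\Gamma\le n$, the module $\partial C_n$ is projective~\cite[VIII.2.1]{Br}.
Choose an equivariant linear map $\theta:\partial C_n\to C_n$ such that $\partial\theta$ is the identity, and set
\begin{equation}
\phi_j=\psi_j\quad(j<n),\qquad\phi_n=\theta\partial\psi_n,\qquad\phi_j=0\quad(j>n).
\end{equation}
This is a chain map, because $\partial\phi_n=\partial\psi_n=\phi_{n-1}\partial$ and $\phi_n\partial=\theta\psi_{n-1}\partial^2=0$.
There are finitely many orbits of $n$--simplices of diameter at most $D_n$.
Hence $\theta\partial$ sends each of these simplices to a combination of boundedly many simplices of bounded diameter.
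Thus $\phi$ is a polynomial filling.
\end{proof}

\section{Some norm estimates for coefficients of the regular representation}
\label{sec:normest}

Throughout this section, $\Gamma$ has a filling of dimension $n$ and volume $V$, and $\kappa$ is as in Theorem~\ref{thm:median}.
Our goal is the following estimate.

\begin{prop}\label{prop:ineq}
There is a constant $C$ such that for all $r\ge0$ and all $\xi,\eta\in\ell^2(\Gamma)$ supported in $B_r$,
\begin{equation}\label{eq:coeff}
\bigg(\sum_{g\in\Gamma}|\langle\lambda_g\eta,\xi\rangle|^{2n}\bigg)^{1/2n}\le C(1+r)V(r)^{1/n}\|\xi\|_2\|\eta\|_2.
\end{equation}
\end{prop}

We begin by repeating the computation of section~\ref{sec:free}.

\begin{lemma}\label{lem:min}
Let $\alpha$ and $\beta$ be nonnegative functions supported in $B_r$, and let
\begin{equation}
m(g)=\sum_{y\in\Gamma}\min\big(\alpha(y),\beta(g^{-1}y)\big).
\end{equation}
Then
\begin{equation}
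\sum_gm(g)^{2n}\le\kappa^{-2}V(r)^2\|\alpha\|_1^n\|\beta\|_1^n.
\end{equation}
In particular, for $A\subseteq B_r$ we have
\begin{equation}\label{eq:sets}
\sum_g|A\cap gA|^{2n}\le\kappa^{-2}V(r)^2|A|^{2n}.
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\Gamma$, let
\begin{equation}
a(z)=\sum_{\substack{x\in\Gamma^n\\ z\in H(e;x)}}\prod_{i=1}^n\alpha(x_i),\qquad
b(z)=\sum_{\substack{x\in\Gamma^n\\ z\in H(e;x)}}\prod_{i=1}^n\beta(x_i).
\end{equation}
By~\eqref{eq:Hsize}, $\|a\|_1\le V(r)\|\alpha\|_1^n$ and $\|b\|_1\le V(r)\|\beta\|_1^n$.

Suppose $m(g)>0$, and let $z$ be a median of the probability measure
\begin{equation}
\nu(y)=m(g)^{-1}\min\big(\alpha(y),\beta(g^{-1}y)\big).
\end{equation}
Using~\eqref{eq:median} with $o=e$, we get $\kappa\,m(g)^n\le a(z)$.
Using it with $o=g$, together with~\eqref{eq:Hequiv}, we get
\begin{equation}
\kappa\,m(g)^n\le\sum_{\substack{x\in\Gamma^n\\ z\in H(g;x)}}\prod_{i=1}^n\beta(g^{-1}x_i)=b(g^{-1}z).
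\end{equation}
Therefore
\begin{equation}
\kappa^2\sum_gm(g)^{2n}\le\sum_g\sum_za(z)b(g^{-1}z)=\|a\|_1\|b\|_1,
\end{equation}
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
We may assume that $\xi$ and $\eta$ are nonnegative unit vectors.
For $t>0$, let $m_t$ be the function of Lemma~\ref{lem:min} for $\alpha=t\xi^2$ and $\beta=t^{-1}\eta^2$.
The identity
\begin{equation}
uv=\frac12\int_0^\infty\min(tu^2,t^{-1}v^2)\,\frac{dt}t,\quad(u,v\ge0)
\end{equation}
gives
\begin{equation}\label{eq:integral}
\langle\lambda_g\eta,\xi\rangle=\frac12\int_0^\infty m_t(g)\,\frac{dt}t.
\end{equation}
By Lemma~\ref{lem:min}, $\|m_t\|_{2n}\le(V(r)/\kappa)^{1/n}$ for every $t$.
Also, $m_t$ is supported in $B_{2r}$ and bounded by $\min(t,t^{-1})$, so $\|m_t\|_{2n}\le N\min(t,t^{-1})$, where $N=|B_{2r}|$.
Apply Minkowski's inequality to~\eqref{eq:integral}, using the first bound for $N^{-1}\le t\le N$ and the second for the remaining $t$.
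We find that the left--hand side of~\eqref{eq:coeff} is at most
\begin{equation}
(V(r)/\kappa)^{1/n}\log N+1.
\end{equation}
Since $\log N=O(r)$ and $V(r)\ge1$, this proves~\eqref{eq:coeff}.
\end{proof}

\section{CAT(0) groups}
\label{sec:cat}

Let us call a metric space $(X,d_X)$ {\em conical} if one can choose, for all $z,x\in X$, a constant speed geodesic $\sigma_{z,x}:[0,1]\to X$ from $z$ to $x$ so that
\begin{equation}\label{eq:conical}
d_X(\sigma_{z,x}(t),\sigma_{z,y}(t))\le t\,d_X(x,y),\quad(x,y,z\in X,\ 0\le t\le1).
\end{equation}
CAT(0) spaces are conical~\cite[II.2.2]{BH}, and so are Busemann spaces and injective metric spaces~\cite{Lang}.
An isometric action of $\Gamma$ on $X$ is {\em geometric} if, for some $o\in X$, the sets $\{g\mid d_X(o,go)\le R\}$ are finite and $X$ lies within bounded distance of $\Gamma o$.
In that case $\Gamma$ is finitely generated and $g\mapsto go$ is a quasi--isometry, by the \v Svarc--Milnor lemma.

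\begin{thm}\label{thm:main}
Let $\Gamma$ be a CAT(0) group or, more generally, a group acting geometrically on a conical space.
Then $\cd\Gamma$ is finite.
For every integer $n\ge\max(1,\cd\Gamma)$ there is a polynomial $P$ such that
\begin{equation}\label{eq:main}
\|\lambda(f)\|\le P(r)\,\|f\|_{2n/(2n-1)}
\end{equation}
for all $r\ge0$ and all $f:\Gamma\to\CC$ supported in $B_r$.
\end{thm}

\begin{notation}
Let $\Gamma$ act geometrically on the conical space $X$.
Rescale $X$ so that every point is within distance $1$ of $\Gamma o$, and let $N$ be the number of $g$ with $d_X(o,go)\le3$.
For $p\in\Gamma$ and $y\in X$, let
\begin{equation}
u_p(y)=\max\big(0,\,2-d_X(y,po)\big).
\end{equation}
The vector $u(y)=(u_p(y))_p\in\ell^2(\Gamma)$ has norm at least $1$ and has at most $N$ nonzero entries.
Let $v(y)=u(y)/\|u(y)\|_2$, which is the nearest point to $u(y)$ in the unit ball.
Then
\begin{equation}
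\|v(y)-v(y')\|_2^2\le\|u(y)-u(y')\|_2^2\le2Nd_X(y,y')^2,
\end{equation}
and so
\begin{equation}\label{eq:affinity}
\sum_pv_p(y)v_p(y')\ge1-Nd_X(y,y')^2.
\end{equation}
For $z\in X$, let $E(z,R)=\{g\in\Gamma\mid d_X(z,go)\le R\}$.
\end{notation}

The next lemma says that a nonnegative matrix of propagation $\rho$ attains half of its norm on a ball of radius $O(\rho^2)$.
This is a statement of operator norm localization, in the sense of~\cite{CTWY}.
We shrink a large ball by one unit at a time, using a partition of unity by squares as in the IMS localization formula~\cite{Si}.
Because the error in~\eqref{eq:affinity} is quadratic, the losses are summable.

\begin{lemma}\label{lem:local}
Let $S$ be a bounded operator on $\ell^2(\Gamma)$ whose matrix entries $S(g,h)$ are nonnegative and vanish when $d_X(go,ho)>\rho$.
Let $\Lambda(R)$ be the supremum over $z\in X$ of the norms of the compressions of $S$ to $\ell^2(E(z,R))$.
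Then $\|S\|\le2\Lambda(R_0)$ for every integer $R_0\ge\max(3,18N\rho^2)$.
\end{lemma}

\begin{proof}
Let $R>R_0$ be an integer and let $z\in X$.
For $g\in E(z,R)$, put
\begin{equation}
y_g=\sigma_{z,go}(3/R),\qquad w_p(g)=v_p(y_g).
\end{equation}
Then $\sum_pw_p(g)^2=1$.
We have $d_X(y_g,go)\le R-3$, so the function $w_p$ is supported in $E(po,R-1)$.
If $g,h\in E(z,R)$ and $S(g,h)\ne0$, then $d_X(y_g,y_h)\le3\rho/R$ by~\eqref{eq:conical}, and~\eqref{eq:affinity} gives
\begin{equation}
\sum_pw_p(g)w_p(h)\ge1-\frac{9N\rho^2}{R^2}.
\end{equation}
Thus, for nonnegative unit vectors $\xi,\eta$ supported in $E(z,R)$,
\begin{equation}
\begin{aligned}
\Big(1-\frac{9N\rho^2}{R^2}\Big)\langle S\eta,\xi\rangle
&\le\sum_p\langle S(w_p\eta),w_p\xi\rangle \\
&\le\Lambda(R-1)\sum_p\|w_p\eta\|_2\|w_p\xi\|_2\le\Lambda(R-1),
\end{aligned}
\end{equation}
where the last step is the Cauchy--Schwarz inequality.
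The norm of a nonnegative matrix can be computed on nonnegative vectors, so $\Lambda(R-1)\ge(1-9N\rho^2R^{-2})\Lambda(R)$.
Since $\Lambda(R)\to\|S\|$ as $R\to\infty$, we obtain
\begin{equation}
\Lambda(R_0)\ge\|S\|\prod_{R>R_0}\Big(1-\frac{9N\rho^2}{R^2}\Big)\ge\|S\|\Big(1-\frac{9N\rho^2}{R_0}\Big)\ge\frac{\|S\|}2.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Finiteness of $\cd\Gamma$ is a standard nerve argument.
Let $Y$ be the simplicial complex with vertex set $\Gamma$ whose simplices are the finite sets $F$ such that $Fo$ has diameter at most $4$.
It is locally finite and finite dimensional, and $\Gamma$ acts on it with finite stabilizers.
The functions $u_p/\sum_{p'}u_{p'}$ define a continuous equivariant map $X\to Y$.
For a $\QQ\Gamma$--module $W$, consider the maps in Borel equivariant cohomology
\begin{equation}
H^j(\Gamma;W)\to H^j_\Gamma(Y;W)\to H^j_\Gamma(X;W).
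\end{equation}
Their composite is an isomorphism, because $X$ is contractible by~\eqref{eq:conical}.
The middle group vanishes for $j>\dim Y$, because the rational simplicial chain groups of $Y$ are projective $\QQ\Gamma$--modules.
Hence $\cd\Gamma\le\dim Y$.

Next, $\Gamma$ is polynomially combable.
Given $R$, take $T=R$.
For $g\in B_R$, choose $s_t(g)$ so that $s_t(g)o$ is within distance $1$ of $\sigma_{o,go}(t/T)$, with $s_0(g)=e$ and $s_T(g)=g$.
For $|t-t'|\le1$ we have
\begin{equation}
d_X(s_t(g)o,s_{t'}(h)o)\le2+d_X(go,ho)+d_X(o,ho)/T.
\end{equation}
This implies~\eqref{eq:comb}, as the orbit map is a quasi--isometry.
By Proposition~\ref{prop:filling}, $\Gamma$ has a filling of dimension $n$ with polynomially bounded volume $V$.

To prove~\eqref{eq:main}, we may assume $f\ge0$.
Let $S$ be the operator with matrix $S(g,h)=f(g^{-1}h)$.
Writing $\check\xi(g)=\xi(g^{-1})$, we have
\begin{equation}\label{eq:Scoeff}
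\langle S\eta,\xi\rangle=\sum_gf(g)\langle\lambda_g\check\eta,\check\xi\rangle,
\end{equation}
so $\|S\|=\|\lambda(f)\|$.
Lemma~\ref{lem:local} applies with $\rho=O(r)$ and $R_0=O(1+r^2)$.
Each set $E(z,R_0)$ lies in a left translate of $B_{R_1}$, for some $R_1=O(1+r^2)$, and $S$ commutes with left translations.
Therefore $\|\lambda(f)\|$ is at most twice the supremum of $|\langle S\eta,\xi\rangle|$ over unit vectors $\xi,\eta$ supported in $B_{R_1}$.
For these, $\check\xi$ and $\check\eta$ are also supported in $B_{R_1}$.
By~\eqref{eq:Scoeff}, H\"older's inequality and Proposition~\ref{prop:ineq},
\begin{equation}
\|\lambda(f)\|\le2C(1+R_1)V(R_1)^{1/n}\|f\|_{2n/(2n-1)},
\end{equation}
and the constant on the right is polynomially bounded in $r$.
\end{proof}

\begin{cor}\label{cor:averages}
Let $\Gamma$, $n$ and $P$ be as in Theorem~\ref{thm:main}, and let $A\subseteq B_r$ be nonempty.
Then
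\begin{equation}\label{eq:averages}
\bigg\|\frac1{|A|}\sum_{g\in A}\lambda_g\bigg\|\le P(r)\,|A|^{-1/2n},
\end{equation}
and $|AF|\ge P(r)^{-2}|A|^{1/n}|F|$ for every finite $F\subseteq\Gamma$.
Every amenable subgroup of $\Gamma$ meets $B_r$ in at most $P(r)^{2n}$ elements.
\end{cor}

\begin{proof}
The first inequality is~\eqref{eq:main} for $f=1_A/|A|$.
The second follows from it and the identity $|A|\,|F|=\langle\lambda(1_A)1_F,1_{AF}\rangle$.
If $A$ lies in an amenable subgroup, then the norm in~\eqref{eq:averages} equals $1$.
\end{proof}

We also get a counterpart of~\cite[Proposition~3.5]{AD}, for automorphisms that need not preserve a length function.

\begin{prop}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, let $G$ be a group of automorphisms of $\Gamma$ and let $\Gamma^G$ be the subgroup of fixed elements.
Suppose that for every orbit $\mathcal O$ which is not a singleton, $|\mathcal O\cap B_r|$ is not bounded by any polynomial in $r$.
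Then the fixed--point subalgebra of $C^*_r(\Gamma)$ is $C^*_r(\Gamma^G)$, and each of its states extends in exactly one way to a $G$--invariant state of $C^*_r(\Gamma)$.
\end{prop}

\begin{proof}
The canonical conditional expectation $\mathcal E$ onto $C^*_r(\Gamma^G)$ is $G$--invariant, so invariant extensions exist.
The Fourier coefficients of a fixed element $a$ are square summable and constant on orbits, so $a=\mathcal E(a)$.
If $\omega$ is an invariant state and $g\notin\Gamma^G$ has orbit $\mathcal O$, then~\eqref{eq:averages} gives $|\omega(\lambda_g)|\le P(r)|\mathcal O\cap B_r|^{-1/2n}$ for all large $r$.
Hence $\omega(\lambda_g)=0$, and $\omega=\omega\circ\mathcal E$.
\end{proof}

\begin{ques}\label{qn}
Can the exponent $2n/(2n-1)$ in Theorem~\ref{thm:main} be replaced by $2$, or at least by every $q<2$?
Does~\eqref{eq:main} hold for every group with a polynomial filling of dimension $n$?
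\end{ques}

\section{Subgroups of automatic groups}
\label{sec:auto}

For automatic groups we have no analogue of Lemma~\ref{lem:local}.
Nilpotent subgroups, however, contain almost invariant sets of small diameter, and to these we can apply~\eqref{eq:sets} directly.
Recall that
\begin{equation}
BS(k,l)=\langle a,t\mid ta^kt^{-1}=a^l\rangle,\quad(k,l\in\ZZ\setminus\{0\}).
\end{equation}

\begin{thm}\label{thm:sub}
Let $\Gamma$ be an automatic group with $\cd\Gamma<\infty$ or, more generally, a group with a polynomial filling.
\begin{itemize}
\item[(i)] If $L$ is a nilpotent subgroup of $\Gamma$, not necessarily finitely generated, then $|L\cap B_r|$ is bounded by a polynomial in $r$.
\item[(ii)] If $|k|\ne|l|$, then $BS(k,l)$ does not embed in $\Gamma$.
\item[(iii)] Every finitely generated, virtually nilpotent--by--abelian subgroup of $\Gamma$ is virtually nilpotent.
\end{itemize}
\end{thm}

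\begin{proof}
By Proposition~\ref{prop:filling}, in either case $\Gamma$ has a filling of some dimension $n$ with polynomially bounded volume $V$.

\medskip\noindent
(i):
Suppose $L$ has nilpotency class at most $c\ge1$, and let $r\ge1$.
Below, $C_1$, $C_2$ and $s$ do not depend on $r$ or $m$.
Let $m\ge1$, let $g_1,\ldots,g_m\in L\cap B_r$ and put $U=\{e,g_1^{\pm1},\ldots,g_m^{\pm1}\}$.

We first bound $|U^T|$ for $T\ge1$.
Expand a word in the $g_i$ as a power series in noncommuting variables $X_i$, by substituting $1+X_i$ for $g_i$.
By Magnus's theorem~\cite[Chapter~5]{MKS}, the terms of degree at most $c$ determine the value of the word in the free nilpotent group of class $c$, hence in $L$.
There are at most $cm^c$ nonconstant monomials of degree at most $c$.
For a word of length at most $T$, a coefficient in degree $i$ is an integer of absolute value at most $\binom{T+i-1}i\le T^i$.
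Thus
\begin{equation}
|U^T|\le(3T^c)^{cm^c}.
\end{equation}
It follows that $|U^{Jm}|<2^J$ for $J=C_1m^{c+1}$, if the integer $C_1$ is large enough.
So there is $j$ with $0\le j<J$ and $|U^{(j+1)m}|\le2|U^{jm}|$.

Let $A=U^{(j+1)m}\subseteq B_{Jmr}$.
For $g\in U^m$, the set $A\cap gA$ contains $U^{jm}$, and so it has at least $|A|/2$ elements.
Now~\eqref{eq:sets} gives
\begin{equation}\label{eq:Um}
|U^m|\le4^n\kappa^{-2}V(Jmr)^2\le C_2(mr)^s.
\end{equation}

Call the sequence $g_1,\ldots,g_m$ {\em independent} if the set
\begin{equation}
\Pi=\{g_1^{\eps_1}\cdots g_m^{\eps_m}\mid\eps_i\in\{0,1\}\}\subseteq U^m
\end{equation}
has $2^m$ elements.
For such a sequence,~\eqref{eq:Um} gives $2^m\le C_2(mr)^s$, so $m=O(\log(2r))$.
Take an independent sequence in $L\cap B_r$ of maximal length, possibly empty.
For each $g\in L\cap B_r$, maximality implies that $\Pi g$ meets $\Pi$.
Hence $L\cap B_r\subseteq\Pi^{-1}\Pi$ and $|L\cap B_r|\le4^m$, which is polynomially bounded in $r$.

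\medskip\noindent
(ii):
We may assume $|k|<|l|$.
Given $j\in\ZZ$, write $j=bl+i$ with $|i|<|l|$ and $|bl|\le|j|$.
Then $a^j=ta^{bk}t^{-1}a^i$ and $|bk|\le|k/l|\,|j|$.
Iterating, we see that $a^j$ has length $O(\log(2+|j|))$ in $BS(k,l)$.
An embedding would therefore produce an infinite cyclic subgroup of $\Gamma$ that meets $B_r$ in exponentially many elements, contrary to~(i).

\medskip\noindent
(iii):
After passing to finite index, we have a finitely generated subgroup $G$ whose commutator subgroup $L$ is nilpotent.
The ball of radius $r$ in $G$ meets polynomially many cosets of $L$, since $G/L$ is abelian.
It meets each of them in at most $|L\cap B_{Cr}|$ elements, for a constant $C$.
By~(i), $G$ has polynomial growth.
Being solvable, it is virtually nilpotent by the Milnor--Wolf theorem.
\end{proof}

Part~(iii) covers polycyclic subgroups, as well as finitely generated subgroups that are metabelian or solvable and linear.
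For instance, $SL_3(\ZZ)$ contains a polycyclic group of exponential growth, so it does not embed in an automatic group of finite rational cohomological dimension.
When the automatic group is itself solvable, no hypothesis on the dimension is needed.

\begin{cor}\label{cor:solv}
Every solvable automatic group is virtually abelian.
\end{cor}

\begin{proof}
Let $\Gamma$ be such a group.
Automatic groups are of type $FP_\infty$~\cite{Al}, and a solvable group of type $FP_\infty$ has finite virtual cohomological dimension, by a theorem of Kropholler~\cite{Kr}.
In particular, $\cd\Gamma<\infty$.
A solvable group of finite cohomological dimension is torsion--free of finite rank, and hence virtually nilpotent--by--abelian, by a theorem of Mal'cev (see~\cite{LR}).
So $\Gamma$ is virtually nilpotent, by Theorem~\ref{thm:sub}(iii).
Finally, subgroups of finite index in automatic groups are automatic, and a nilpotent automatic group is virtually abelian~\cite[Theorems~4.1.4 and~8.2.8]{Ep}.
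\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} B. Abadie and K. Dykema, {\em Unique ergodicity of free shifts and some other automorphisms of C$^*$--algebras}, J. Operator Theory {\bf 61} (2009), 279--294.

\bibitem{Al} J. M. Alonso, {\em Combings of groups}, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. {\bf 23}, Springer, 1992, 165--178.

\bibitem{Ba} I. B\'ar\'any, {\em A generalization of Carath\'eodory's theorem}, Discrete Math. {\bf 40} (1982), 141--152.

\bibitem{BP} S. Barr\'e and M. Pichot, {\em Intermediate rank and property RD}, arXiv:0710.1514.

\bibitem{BN} A. Boyer and T. Nguyen, {\em Property RD for $\widetilde A_2$ groups and boundary representations}, arXiv:2610.26506.

\bibitem{BH} M. R. Bridson and A. Haefliger, {\em Metric Spaces of Non-positive Curvature}, Springer, 1999.

\bibitem{Br} K. S. Brown, {\em Cohomology of Groups}, Springer, 1982.

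\bibitem{Ch} I. Chatterji, {\em Introduction to the rapid decay property}, arXiv:1604.06387.

\bibitem{CR} I. Chatterji and K. Ruane, {\em Some geometric groups with rapid decay}, Geom. Funct. Anal. {\bf 15} (2005), 311--339.

\bibitem{CTWY} X. Chen, R. Tessera, X. Wang and G. Yu, {\em Metric sparsification and operator norm localization}, Adv. Math. {\bf 218} (2008), 1496--1511.

\bibitem{DKW} D. Dotterrer, T. Kaufman and U. Wagner, {\em On expansion and topological overlap}, Geom. Dedicata {\bf 195} (2018), 307--317.

\bibitem{Ep} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, {\em Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{Ge} S. M. Gersten, {\em Dehn functions and $l_1$--norms of finite presentations}, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. {\bf 23}, Springer, 1992, 195--224.

\bibitem{GS} S. M. Gersten and H. B. Short, {\em Rational subgroups of biautomatic groups}, Ann. of Math. {\bf 134} (1991), 125--158.

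\bibitem{Gr} M. Gromov, {\em Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. {\bf 20} (2010), 416--526.

\bibitem{Haa} U. Haagerup, {\em An example of a non nuclear C$^*$--algebra, which has the metric approximation property}, Invent. Math. {\bf 50} (1979), 279--293.

\bibitem{Hark} A. Harkins, {\em Combing lattices of soluble Lie groups}, Ph.D. thesis, University of Newcastle, 2001.

\bibitem{dlH} P. de la Harpe, {\em Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I {\bf 307} (1988), 771--774.

\bibitem{J} P. Jolissaint, {\em Rapidly decreasing functions in reduced C$^*$--algebras of groups}, Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem{Kr} P. H. Kropholler, {\em On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra {\bf 90} (1993), 55--67.

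\bibitem{Laf} V. Lafforgue, {\em A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\CC)$}, J. Lie Theory {\bf 10} (2000), 255--267.

\bibitem{Lang} U. Lang, {\em Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. {\bf 5} (2013), 297--331.

\bibitem{LR} J. C. Lennox and D. J. S. Robinson, {\em The Theory of Infinite Soluble Groups}, Oxford University Press, 2004.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, {\em Combinatorial Group Theory}, Interscience, 1966.

\bibitem{Me} R. Meyer, {\em Combable groups have group cohomology of polynomial growth}, Q. J. Math. {\bf 57} (2006), 241--261.

\bibitem{RRS} J. Ramagge, G. Robertson and T. Steger, {\em A Haagerup inequality for $\widetilde A_1\times\widetilde A_1$ and $\widetilde A_2$ buildings}, Geom. Funct. Anal. {\bf 8} (1998), 702--731.

\bibitem{Rees} S. Rees, {\em The development of the theory of automatic groups}, in In the Tradition of Thurston II, Springer, 2022.

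\bibitem{Ro} V. Roman'kov, {\em Polycyclic, metabelian or soluble of type $(FP)_\infty$ groups with Boolean algebra of rational sets and biautomatic soluble groups are virtually abelian}, Glasg. Math. J. {\bf 60} (2018), 209--218.

\bibitem{Si} B. Simon, {\em Semiclassical analysis of low lying eigenvalues, I}, Ann. Inst. H. Poincar\'e Sect. A {\bf 38} (1983), 295--308.

\end{thebibliography}

\end{document}
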